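\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\grid}{\mathrm{grid}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\eps}{\varepsilon}

\title{Dynamic Graph Minors in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give data structures that process edge insertions and deletions in an $n$-vertex graph $G$ and answer the following queries:
\begin{itemize}
\item Minor containment: for a fixed graph $H$, is $H$ a minor of $G$?
\item Minor-closed properties: for a fixed minor-closed class $\mathcal C$, does $G$ belong to $\mathcal C$?
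\item Rooted minors, provided $G$ excludes a fixed minor: for instance, can $k$ given pairs of vertices be joined by disjoint paths?
\end{itemize}
Every operation takes expected amortized time $\log^c n$, where $c$ depends only on the fixed parameters. The answers are always correct. Polylogarithmic bounds were previously known for planarity and for planar $H$.

The main tool is a reversible form of the irrelevant vertex technique. We delete vertices in groups chosen so that, whichever edges are inserted later, almost all of them stay irrelevant for a reason that can be checked locally.
\end{abstract}

\section{Introduction}

Robertson and Seymour showed that containment of a fixed minor, and hence every minor-closed property, is decidable in polynomial time~\cite{GM13,GM20}. Their algorithm deletes \emph{irrelevant vertices} until the treewidth is small, and then runs dynamic programming. It is among the founding results of parameterized complexity, and thus a natural target for the theory of parameterized dynamic data structures.

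The second half of this algorithm has a dynamic counterpart in the dynamic treewidth data structures~\cite{KMNPS23,Kor25}. These suffice when large treewidth by itself settles the answer. That is the case when testing for a planar minor~\cite{KMNPS23}. As Dadush, Pilipczuk, Reinald, Soko{\l}owski and W{\l}odarczyk~\cite{DPRSW26} showed, it is also the case for long paths and detours, once insertions are delayed separately in each biconnected component. For a non-planar minor, large treewidth settles nothing, and one needs the first half of the algorithm as well. We make it dynamic and obtain the following.

\begin{theorem}\label{thm:minor}
For every graph $H$ there are a constant $c$ and a randomized data structure that maintains an $n$-vertex graph $G$ under the following operations, each in expected amortized time $\Oh(\log^c n)$.
\begin{itemize}[nosep]
\item \textsc{Insert}$(u,v)$ and \textsc{Delete}$(u,v)$: add or remove the edge $uv$;
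\item \textsc{HasMinor}$()$: decide whether $H$ is a minor of $G$.
\end{itemize}
Initialization on an edgeless graph takes time $\Oh(n\log^c n)$. The answers are always correct, and the time bound holds against an adaptive adversary.
\end{theorem}

No assumption is made on $G$. A minor-closed class has finitely many minimal excluded minors~\cite{GM20}, so we get a meta-theorem.

\begin{corollary}\label{cor:closed}
Membership of a fully dynamic graph in any fixed minor-closed class can be maintained in polylogarithmic expected amortized time per update.
\end{corollary}

This covers embeddability in a fixed surface, linkless and knotless embeddability, and being planar after deleting $k$ vertices. For planarity, Eppstein, Galil, Italiano and Spencer~\cite{EGIS96} achieved amortized time $\Oh(\sqrt n)$, and Holm and Rotenberg~\cite{HR20} improved it to $\Oh(\log^3 n)$ by analyzing how planar embeddings change. For planar $H$, dynamic treewidth gives time $\Oh(\log n)$~\cite{Kor25}. We know of no earlier polylogarithmic bound for general $H$. Even statically, time $n^{1+o(1)}$ was reached only recently, by Korhonen, Pilipczuk and Stamoulis~\cite{KPS24}; see~\cite{HJ26} for the associated decomposition. Time $\Omega(\log n)$ is necessary already for planarity~\cite{PD06}.

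Theorem~\ref{thm:minor} follows from a result on rooted minors. The $h$-folio of a vertex set $Z$, defined in Section~\ref{sec:prelim}, lists the minors rooted at $Z$ with at most $h$ further vertices. In particular, it tells which pairings of $Z$ are realized by disjoint paths.

\begin{theorem}\label{thm:folio}
For every $h$ there are a constant $c$ and a data structure, with the guarantees of Theorem~\ref{thm:minor}, that maintains a graph promised to stay $K_h$-minor-free under \textsc{Insert}, \textsc{Delete}, and
\begin{itemize}[nosep]
\item \textsc{Folio}$(Z)$: given a set $Z$ of at most $h$ vertices, return its $h$-folio.
\end{itemize}
\end{theorem}

\paragraph*{Techniques.}
As in~\cite{DPRSW26}, we answer queries in a subgraph of small treewidth. We reach it through a chain $G=G_0\supseteq G_1\supseteq\dots\supseteq G_L$ with $L\le\log_2 n$. Each graph arises from the previous one by deleting irrelevant vertices, and $G_j$ is $n/2^j$ vertices away from having polylogarithmic treewidth.

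A change in $G_j$ can make deleted vertices relevant. They must be restored, which causes further changes in $G_{j+1}$. Hierarchies of this kind usually lose at least a constant factor per level, which limits them to update time $n^{o(1)}$; see for example~\cite{KNPS24}. We lose only a factor $1+\Oh(1/\log n)$ per level, thanks to two observations.

First, a restored vertex is not treated as an obstacle. We try to certify the nearby deleted vertices afresh, using walls fixed in advance. The graph stays minor-free, so the Flat Wall Theorem applies to its \emph{final} state. Inside a flat wall the relevant folios only grow, so they change a bounded number of times. Hence, with few exceptions, the vertices that ever fail the test cannot be spread over a large wall.

Second, we can delete groups of vertices in which every subset of relative size $\Omega(1/\log n)$ \emph{is} spread over a wall. We find such groups by random sampling and semidefinite programming, although we see only a compressed version of $G_j$.

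\section{Preliminaries}\label{sec:prelim}

We fix $h\ge5$ and write \emph{minor-free} for $K_h$-minor-free. All constants, including exponents hidden in $\polylog n$, may depend on $h$. Auxiliary graphs may have parallel edges, which we store as one entry of an adjacency list.

\subsection{Combinatorial properties of graphs}

\paragraph{Folios.}
Let $Z\subseteq V(G)$. A \emph{$Z$-rooted minor} is a simple graph $J$ with a map $Z\to V(J)$, not necessarily injective, that has a minor model in $G$ placing each $z\in Z$ in the branch set of its image. The \emph{$d$-folio} of $Z$ in $G$ is the set of $Z$-rooted minors with at most $d$ vertices outside the image. For bounded $d$ and $|Z|$ it has bounded size and can be computed, with models, in polynomial time~\cite{GM13}.

Let $F,F'$ be graphs containing a set $T$ of \emph{terminals}. We write $F\equiv^d_TF'$ if $Z$ has the same $d$-folio in $(F\cup C)-S$ and in $(F'\cup C)-S$ whenever $C$ is a graph meeting each of $F,F'$ exactly in $T$, $S\subseteq T$, and $Z\subseteq V(C)\setminus S$ has size at most $d$. This relation survives gluing a common graph along $T$, deleting a terminal, and forgetting a terminal. It holds if $T$ has the same $d$-folio in $F$ and $F'$. Indeed, the portion of a model inside $F$, with unused terminals as singleton branch sets, is a model of a member of that folio and can be exchanged.

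\paragraph{Grids and divisions.}
Let $\grid(G)$ be the side length of the largest square grid minor of $G$. In minor-free graphs, $\tw(G)=\Oh(\grid(G))$~\cite{DH08}. For $X\subseteq V(G)$, every graph has a separation of order at most $\tw(G)+1$ with at most $\frac23|X|$ vertices of $X$ strictly on either side.

We use the standard recurrence behind $r$-divisions~\cite{Fre87}.

\begin{fact}\label{fact:rec}
Start with a set of size $x_0$. Repeatedly replace a set of size $x>p$ by two sets, each of size at least $x/4$, of total size $x+\Oh(x^{2/3})$. If $p$ is large enough, there are $\Oh(x_0/p)$ splits, and the sum of $x^{2/3}$ over them is $\Oh(x_0/p^{1/3})$.
\end{fact}

With the linear-time separators of Reed and Wood~\cite{RW09}, this gives the following.

\begin{fact}\label{fact:div}
Given a minor-free graph on $N$ vertices and a large enough $r$, in time $\Oh(N\log N)$ one can write it as a union of $\Oh(N/r+1)$ edge-disjoint subgraphs with at most $r$ vertices each, such that the shared vertices, counted with multiplicity, number $\Oh(N/r^{1/3})$. We call this an \emph{$r$-division}.
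\end{fact}

\paragraph{Walls.}
We use walls as in~\cite{KTW18}. An \emph{$r$-wall} is a subdivided hexagonal grid made of $r$ horizontal and $r$ vertical paths. Its inner faces are \emph{bricks}, its outer cycle is the \emph{perimeter}, and its outermost paths meet in four \emph{corners}. A \emph{subwall} is a wall made of subpaths of these paths, not necessarily consecutive ones.

For a wall $W$ in $G$, a \emph{bridge} is either an edge outside $W$ with both ends on $W$, or a component of $G-V(W)$ with its edges to $W$. The \emph{compass} is the union of $W$ and all bridges with an attachment off the perimeter. Its vertices off the perimeter are \emph{inner}; they form a component of the graph obtained by deleting the perimeter. We call $W$ \emph{flat} in $G$ if
\begin{itemize}[nosep]
\item any two attachments of a bridge lie on a common brick or both on the perimeter, and
\item the compass has no two disjoint paths joining the diagonally opposite corners.
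\end{itemize}
Flatness can be tested in time polynomial in the size of the compass. It is unaffected by subdividing edges and persists in subgraphs containing $W$. It passes to subwalls with the same perimeter, and to subwalls avoiding the perimeter, whose corners can be joined to those of $W$ by disjoint paths. Disjoint subwalls lying side by side in a flat wall have disjoint compasses.

We need two results on walls. The first is~\cite[Theorem 1.5]{KTW18}, after discarding the outer layers of the subwall found there.

\begin{theorem}[Flat Wall Theorem~\cite{GM13,KTW18}]\label{thm:fwt}
There are constants $a,C$ such that for every $Cr$-wall in a minor-free graph $G$, there is a set $A$ of at most $a$ vertices and an $r$-subwall that avoids $A$ and is flat in $G-A$.
\end{theorem}

\begin{theorem}[\cite{GM13,GM22}]\label{thm:irr}
For every $k$ there is $\rho(k)\ge5$ with the following property. Let $W$ be flat in $G$, and let $\beta$ be a brick with more than $\rho(k)$ paths of $W$ on each side. Let $W_\beta$ be the subwall formed by the $\rho(k)$ nearest paths on each side. Suppose $G$ has at most $k$ disjoint paths with no end in the compass of $W_\beta$. Then disjoint paths with the same ends exist after removing the edges and non-wall vertices of all bridges attached to $\beta$.
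\end{theorem}

This is~\cite[(3.1)]{GM22} combined with the Two Paths Theorem (see~\cite[Theorem 1.3]{KTW18}). By the latter, the compass of $W_\beta$ becomes planar after replacing some connected sets with at most three neighbors by cliques on those neighbors. Away from the perimeter, these replacements do not affect the existence of the paths. The concentric cycles of $W_\beta$ then insulate all vertices near $\beta$, which the former result deletes one by one.

A \emph{leg} of a wall is a path that starts outside the wall, at its \emph{foot}, and meets the wall only in its last vertex. A \emph{legged wall} comes with disjoint legs, one ending in each intersection of a horizontal and a vertical path off the perimeter. Subwalls of a legged wall are legged.

\begin{fact}\label{fact:legs}
Consider a model of the $4r\times4r$ grid in which each branch set is adjacent to its own vertex outside the model. Then there is a legged $r$-wall whose feet are among these vertices and which otherwise lies in the model.
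\end{fact}

To see this, draw an $r$-wall in the grid with every horizontal edge subdivided once, lift it to the model, and route the legs through the branch sets of the subdividing vertices.

\subsection{Dynamic data structures}

\paragraph{Dynamic kernels.}
We must handle polylogarithmic treewidth, and switch vertices of large degree on and off. Dynamic treewidth~\cite{Kor25} supports neither within our time bounds, so we use the following substitute, proved in Appendix~\ref{app:dk}.

\begin{lemma}\label{lem:dk}
Fix $d$, and let $w\ge1$. There are $\pi=(w\log n)^{\Oh(1)}$ and a randomized data structure that maintains a minor-free graph $G$, initially edgeless, and a set $U$ of \emph{active} vertices, initially empty. It supports edge updates and activating or deactivating a vertex. If $\tw(G[U])\le w$ throughout, then with high probability $\nu\le n^{\Oh(1)}$ operations take time $\pi(n+\nu)$.

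At any moment one may open a \emph{session} on a private copy of $(G,U)$. In a session one may \emph{expose} any vertex, and insert or delete edges between exposed vertices, keeping $G$ minor-free. Each such operation takes amortized time $\pi$. Writing $X$ for the set of exposed vertices, the session explicitly maintains a minor-free graph $K$ and a set $T$ with $X\subseteq T\subseteq V(K)\subseteq V(G)$ such that:
\begin{enumerate}[label=\textup{(S\arabic*)},nosep]
\item $K\equiv^d_TG[U\cup X]$;
\item $|V(K)|\le\pi(|X|+1)$, and every component of $K-T$ has at most $\pi$ vertices in its closed neighborhood;
\item $K$ changes only by subdividing edges and adding vertices and edges, except that deleting $uv$ also removes one edge with ends $u,v$.
\end{enumerate}
Property \textup{(S1)} holds regardless of the random choices and of the promise on treewidth.
\end{lemma}

\section{Dynamic rooted minors}

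This section proves Theorem~\ref{thm:folio}. Section~\ref{sec:cert} defines certificates of irrelevance, Section~\ref{sec:groups} shows how to choose the vertices to delete, and Section~\ref{sec:ds} gives the data structure.

\subsection{Certifying irrelevant vertices in flat walls}\label{sec:cert}

Our certificates use the idea that the inside of a flat wall behaves like a graph with a bounded boundary; compare the combing of linkages in~\cite{GST23}. The constants below depend on a fixed $d$.

Consider a minimal model of a rooted minor of bounded size with boundedly many roots, and a set $A$ of at most $a$ vertices. Call a vertex of the model \emph{special} if it is a root, lies in $A$, is an end of an edge between branch sets, or has degree other than two. Removing $A$ and all edges at special vertices leaves a bounded number of disjoint paths, possibly trivial. We call them the \emph{linkage} of the model. Replacing them by any disjoint paths outside $A$ with the same ends gives another model of the same rooted minor.

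Let $k_0$ bound the number of paths when there are at most $d$ roots and $2d$ branch sets. Put $q=2k_0+1$ and $r_0=6(q+2)\rho(k_0)$. A \emph{frame} is an $r_0$-wall $W$. For $1\le i\le q+1$, let $W_i$ be obtained from $W$ by dropping the $3i\rho(k_0)$ outermost paths on each side.

Suppose that a frame $W$ is flat in $K-A$, where $|A|\le a$, and that $P\subseteq V(K)$ avoids $W$. Define $F_i(P)$ by taking the compass of $W_i$ in $K-A$, deleting $P$, and adding $A$ with all edges between $A$ and the remaining inner vertices. Its terminals are $A$ and the vertices on the perimeter of $W_i$ that have degree three in $W$. The \emph{folio} of $F_i(P)$ is the $d$-folio of these terminals. It has at most $\varphi$ members, for a constant $\varphi$.

We say that $(W,A)$ \emph{certifies $v$ after $P$} if $v\notin V(W)\cup P$ lies in the compass of $W_{q+1}$, and $F_i(P)$ and $F_i(P\cup\{v\})$ have the same folio for every $i\le q$.

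\begin{lemma}\label{lem:sound}
If $(W,A)$ certifies $v$ after $P$, then $K-P\equiv^d_TK-P-v$ for every $T\subseteq V(K)\setminus P$ that avoids the compass of $W$ in $K-A$.
\end{lemma}
\begin{proof}
Take $C,S,Z$ as in the definition of $\equiv^d_T$, and a minimal model in $G'=((K-P)\cup C)-S$. The frame is flat in $G'-A$.

For $i\le q$, let $\mathcal B_i$ be the set of bricks of $W$ that meet the perimeter of $W_i$. Subwalls $W_\beta$ coming from different sets $\mathcal B_i$ have disjoint compasses. The linkage has at most $2k_0$ ends, so for some $i$ no end lies in the compass of any $W_\beta$ with $\beta\in\mathcal B_i$. Apply Theorem~\ref{thm:irr} to these bricks in turn, each time removing the bridges for good.

At the perimeter of $W_i$, the resulting model uses only edges of $W$. Hence its portion outside $F_i(P)$, including the roots, meets $F_i(P)$ only in terminals. Exchanging its portion inside $F_i(P)$ for one inside $F_i(P\cup\{v\})$ gives a model in $G'-v$.
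\end{proof}

Let $k_1$ bound the number of paths in the linkage for a member of the folio of $F_i(P)$. Put
\[
c_0=2k_1q\varphi,\qquad c_1=c_0(a+1)(q\varphi+1)+1 .
\]
A \emph{tile} is a legged $r_1$-wall, where $r_1$ is a large even constant. Its frame consists of the $r_0/2$ outermost paths on each side. We fix $c_1$ of its legs that end inside the central brick of the frame, more than $3\rho(k_1)$ paths away from the frame and from each other. Their feet are \emph{marked}.

\begin{lemma}\label{lem:sparse}
Suppose a tile with frame $W$ is flat in $K-A$, where $|A|\le a$, and its legs avoid $A$. Suppose $P$ meets the tile and its legs only in feet. Then $(W,A)$ certifies after $P$ all but at most $c_0$ of the marked feet outside $P$.
\end{lemma}
\begin{proof}
Every marked foot lies in the compass of $W_{q+1}$. Fix $i\le q$ and a minimal model of a member of the folio of $F_i(P)$. The portion of the tile bounded by the perimeter of $W_i$ is a flat wall in $F_i(P)-A$. Each marked foot $v\notin P$ lies in a bridge attached to a brick $\beta_v$ at the end of its leg. The subwalls around these bricks in Theorem~\ref{thm:irr}, with $k=k_1$, have disjoint compasses. So for all but $2k_1$ choices of $v$, the model can be rerouted to avoid $v$. Sum over the at most $q\varphi$ choices of $i$ and of the member.
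\end{proof}

We also need two counting lemmas about the compasses of disjoint walls. In both, $\Omega_1,\dots,\Omega_t$ are disjoint connected subgraphs of a graph $K$, and $A_i$ is a set of at most $a$ vertices outside $\Omega_i$. An \emph{$i$-flap} is a component of $K-A_i-V(\Omega_i)$ adjacent to $\Omega_i$.

\begin{lemma}\label{lem:cong}
If a vertex $y$ lies in an $i$-flap with at most $M$ vertices for every $i$, then $t<(M+2)^{a+1}$.
\end{lemma}
\begin{proof}
Let $Q\ni y$ be a connected set of $M+1$ vertices, or the whole component of $y$ if that is smaller. For every $i$, the set $Q$ meets $\Omega_i$ or $A_i$. The former happens at most $M+1$ times. For each $x\in Q$, the indices with $x\in A_i$ satisfy the hypothesis in $K-x$ with $a-1$ in place of $a$. So the largest possible $t$ satisfies $t(a)\le(M+1)(1+t(a-1))$, where $t(-1)=0$.
\end{proof}

\begin{lemma}\label{lem:flaps}
Put $\lambda=2^{3a+6}(a+2)$ and let $B\subseteq V(K)$. Suppose that for every $i$ there are $\lambda$ vertices of $B$, each on $\Omega_i$ or in an $i$-flap, no two in the same $i$-flap. Then $t\le|B|$.
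\end{lemma}
\begin{proof}
Suppose $|B|<t$. Then $B'=B\cup\bigcup_iA_i$ has at most $(a+1)t$ vertices, so at least $t/2$ of the $\Omega_i$ contain at most $2a+2$ vertices of $B'$. For each such $i$, at least $\lambda-2a-2$ of the $i$-flaps meet $B'$. In each of them, choose a path from $\Omega_i$ into the flap that stops at its first vertex of $B'$ there.

Delete each vertex of $B'$ independently with probability $1/2$. A chosen path \emph{survives} if all of $A_i$ is deleted while $\Omega_i$ and the path are untouched. This has probability at least $2^{-3a-3}$. Hence in some outcome more than $2(a+2)t$ paths survive.

Contract every untouched $\Omega_i$ to a vertex. Color these vertices and the remaining vertices of $B'$ red; there are at most $(a+2)t$ of them. Take a minimal forest that connects the red vertices within each component. Its other vertices have degree at least two, so the degrees of the red vertices sum to at most $2(a+2)t$. But the surviving paths from $\Omega_i$ lead to red vertices that are pairwise separated by $\Omega_i$. So the degree of $\Omega_i$ in the forest is at least the number of these paths, a contradiction.
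\end{proof}

\subsection{Extracting removable groups from high-treewidth graphs}\label{sec:groups}

For the rest of this section, frames and tiles are those for $d=h$. Let $r_2$ be so large that Theorem~\ref{thm:fwt} turns a legged $r_2$-wall into a flat wall containing $\lambda+3a$ disjoint tiles, side by side and off its perimeter, each made of consecutive paths. Put $\ell=4r_2$, $k=\ell^2$ and $\mu=\lceil\log_2n\rceil+2$.

Let $F$ be a graph on at most $n$ vertices and let $X\subseteq V(F)$. A \emph{trial} picks two independent uniform rates from $\{1,\frac12,\dots,2^{1-\mu}\}$. It samples the vertices of $X$ independently at the first rate, and samples the result at the second rate. Call the outcome $Y$. A $k$-element set $Q\subseteq Y$ is \emph{rich} if $F-Y$ has a model of the $\ell\times\ell$ grid in which each branch set is adjacent to its own vertex of $Q$. Equivalently, the grid with a pendant root at each vertex is a $Q$-rooted minor of $F-(Y\setminus Q)$.

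\begin{lemma}\label{lem:sample}
For every $s$ there is $g=(s\mu)^{\Oh(1)}$ with the following property. If $\grid(F)>\grid(F-X)+g$, then with probability at least $1/(4\mu^2)$ the set $Y$ contains $s$ vertices, any $k$ of which form a rich set.
\end{lemma}
\begin{proof}
Let $s_1=C(s\mu)^2$ for a large constant $C$, let $g_0=\ell(8s_1+1)$, and let $g=2\mu g_0+s_1$. Take a largest grid model in $F$ and call its branch sets \emph{cells}. For $0\le i\le\mu$, let $\Gamma_i$ be this grid without its $ig_0$ outermost rings. At least $s_1$ cells of $\Gamma_\mu$ meet $X$. Otherwise its rows and columns that avoid $X$ would give $\grid(F-X)\ge\grid(F)-g$.

\emph{First sample.} Let $\gamma_i$ be the least rate at which the expected number of cells of $\Gamma_i$ hit by a sample is at least $s_1$. This is not the smallest available rate, and doubling the rate at most doubles the expectation. So the expectation at rate $\gamma_i$ is below $2s_1$. The $\mu+1$ values $\gamma_i$ are nondecreasing, so $\gamma_i=\gamma_{i+1}$ for some $i$. Suppose this is the first rate. By the Markov and Chernoff bounds, with probability at least $1/2$ the sample hits at most $8s_1$ cells of $\Gamma_i$ and at least $s_1/2$ cells of $\Gamma_{i+1}$.

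Then some band of $\ell$ consecutive rings in $\Gamma_i$ outside $\Gamma_{i+1}$ is not hit. By symmetry, we may assume that at least $\sqrt{s_1/2}$ rows of the grid inside the band are hit. For some power of two $\theta$, at least $\sqrt{s_1/2}/\mu$ of them contain between $\theta$ and $2\theta$ sampled vertices.

\emph{Second sample.} Suppose the second rate is $1/(2\theta)$. Independently, each of these rows is hit by $Y$ with probability at least $1/4$, and missed with probability at least $1/4$. Split them, from top to bottom, into runs of $2\ell+1$ rows. If $C$ is large, then with probability at least $1/2$ there are $s$ runs in which exactly the first row is hit. In each of these first rows, follow a path from the left side of the band to the first vertex of $Y$ on it. We claim that these $s$ vertices are as required.

\emph{Routing.} Take any $k$ of them and split them, from top to bottom, into $\ell$ rounds of $\ell$ vertices. The band supplies $2\ell$ columns avoiding $Y$, with $\ell$ on each side, and the missed rows join them. Send $\ell$ disjoint strands downwards in $\ell$ consecutive columns among these. Using $\ell$ missed rows, we can shift all strands by one column. So we can arrange that at the $\ell$ vertices of a round, the innermost left column is occupied by each strand in turn, reversing the order in alternate rounds. In each round, use one further missed row to join consecutive strands. Cut the strands between rounds and add the interiors of the paths leading to the chosen vertices. This is the required model.
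\end{proof}

The lemma gives a clique of size $s$ in the hypergraph of rich sets. We do not know how to find one quickly, but a set without large independent subsets will do. The next lemma is a hypergraph analogue of Lov\'asz's sandwich theorem~\cite{Lov79}, using the moment relaxation of~\cite{Las01}. A set is \emph{independent} if it contains no hyperedge.

\begin{lemma}\label{lem:sdp}
Given a $k$-uniform hypergraph on $m$ vertices and $s\ge k$, in polynomial time one can either conclude that it has no clique of size $s$, or find a nonempty set $R$ whose independent subsets have size $\Oh(|R|\log m/s)$.
\end{lemma}
\begin{proof}
Introduce variables $y_I\in[0,1]$ for vertex sets $I$ of size at most $k$. Fix $y_\emptyset=1$, and $y_I=0$ for every $k$-set that is not a hyperedge. Require that $\sum_vy_{\{v\}}\ge s-1$, and that the matrix $(y_{I\cup J})_{|I|,|J|\le k/2}$ has no eigenvalue below $-m^{-k}$.

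Given a clique of size $s$, setting $y_I=1$ exactly for its subsets gives sum $s$ and a positive semidefinite matrix. Then the convex feasible region contains a cube of side $m^{-\Oh(k)}$ in the free variables. So the ellipsoid method~\cite{GLS88} either finds a feasible point or rules out a clique.

Let $y$ be feasible. Define a linear functional $\Lambda$ on polynomials of degree at most $k$ in variables $x_v$, by sending each monomial with support $I$ to $y_I$. Let $D$ be an independent set and $z=\sum_{v\in D}x_v$. Modulo the relations $x_v^2=x_v$,
\[
z(z-1)\cdots(z-k+1)=k!\sum_{I\subseteq D,\,|I|=k}\ \prod_{v\in I}x_v ,
\]
so $\Lambda$ vanishes on this product. Since $k$ is even, there is a constant $C$ for which $z(z-1)\cdots(z-k+1)-z+C$ is nonnegative as a univariate polynomial. It is therefore a fixed sum of squares $f(z)^2$ with $\deg f\le k/2$. The multilinear form of $f(z)$ has $\Oh(m^{k/2})$ coefficients, all bounded by a constant. Thus $\Lambda(f(z)^2)\ge-\Oh(1)$, and
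\[
\sum_{v\in D}y_{\{v\}}=\Lambda(z)=\Oh(1).
\]
Finally, group the vertices with $y_{\{v\}}\ge1/m$ into dyadic classes by this weight. Let $R$ be the heaviest class. It has weight $\Omega(s/\log m)$, and its weights agree up to a factor of two.
\end{proof}

\subsection{Dynamic folio}\label{sec:ds}

We first maintain the $h$-folio of a fixed set $Z$ of at most $h$ vertices.

\paragraph{Parameters.}
Put $\eps=1/(32\log_2n)$ and $n_j=n/2^j$. We choose the following in order, with large enough constant factors.
\begin{itemize}[nosep]
\item Take $s=\Theta(\log^2n)$, so that the bound in Lemma~\ref{lem:sdp} is at most $\eps|R|/2$.
\item Take $g$ from Lemma~\ref{lem:sample}, and $w=\Theta(g\log n)$.
\item Take $\pi$ from Lemma~\ref{lem:dk} for this $w$ and for $d=\max(h,k)$.
\item Put $m=\Theta(\pi^6)$ and $M=\Theta((m\pi/\eps)^3)$.
\end{itemize}
All these values are polylogarithmic. Let $L\ge0$ be least with $n_L\le mh/\eps$.

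\paragraph{Dynamic data structure.}
We keep sets $X_0=V(G),X_1,\dots,X_L$, and for each \emph{level} $j<L$ a set $D_j\subseteq X_j\setminus Z$ of \emph{dead} vertices. Put $G_0=G$ and $G_{j+1}=G_j-D_j$. To \emph{revive} a vertex is to remove it from $D_j$. The invariants are:
\begin{enumerate}[label=(I\arabic*),nosep]
\item $X_j\subseteq V(G_j)$ and $|X_j|\le n_j$;
\item $\grid(G_j-X_j)\le jg$, and hence $\tw(G_j-X_j)\le w$;
\item $Z$ has the same $h$-folio in $G_j$ and in $G_{j+1}$.
\end{enumerate}
We store $G$ in an instance \textsc{dk} of Lemma~\ref{lem:dk}. Between operations its active set is $V(G_L)\setminus X_L$. To answer a query, we open a session, expose $X_L\cup Z$, and compute the folio in the resulting graph of polylogarithmic size. This is correct by (S1) and (I3).

Each level $j$ has its own session, in which $X_j\cup Z$ is exposed and whose graph satisfies $K\equiv^d_TG_j$. By (S2), $|V(K)|\le2\pi n_j$.

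\paragraph{Building a level.}
The procedure \textsc{Build}$(j)$ discards levels $j,\dots,L-1$ and makes $V(G_j)\setminus X_j$ the active set, performing deactivations first. If $j=L$, it stops. Otherwise it continues as follows. Initially we call \textsc{Build}$(0)$.

\begin{enumerate}
\item Open the session of level $j$ and expose $X_j\cup Z$.

\item Let $S_0$ be the set of shared vertices of an $m$-division of $K$. Let $S\subseteq T$ consist of $Z$, of $S_0\cap T$, and of the neighbors of all components of $K-T$ that meet $S_0$. By (S2) and the choice of $m$, we have $|S|\le n_j/8$, and each component of $K-S$ has at most $m$ vertices. These components are the \emph{regions}.

\item In each region, run trials on its vertices of $X_j$, in the region with its dead vertices removed. For each trial, list the rich sets and apply Lemma~\ref{lem:sdp}. If this returns a set $R$, declare $R$ a \emph{group} and make its vertices dead. For every rich $Q\subseteq R$, \emph{store} with $R$ a legged $r_2$-wall given by Fact~\ref{fact:legs}, with feet in $Q$. Leave the region after $\Theta(\mu^3)$ consecutive trials without a new group.

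\item Call \textsc{Repair} (Algorithm~\ref{alg:repair}) on every group. Let $X_{j+1}$ consist of $S$ and the revived vertices. Call \textsc{Build}$(j+1)$.
\end{enumerate}

The groups of a level are ordered by their creation. A stored wall and its legs avoid all earlier groups, and meet their own group only in feet. We subdivide stored walls along with $K$, so those from different regions stay disjoint. The time between two builds of level $j$ is a \emph{period} of that level.

\paragraph{Repairs and updates.}
A pair $(W,A)$ is \emph{admissible} for a group $R$ if $W$ is a frame that is a subwall of a wall stored with $R$, $|A|\le a$, and $W$ is flat in $K-A$ with a compass that avoids $Z$ and has at most $M$ vertices. Note that $K$ includes the dead vertices of its own level.

\begin{algorithm}[h]
\caption{\textsc{Repair}$(R)$, for a group $R$ of level $j$}\label{alg:repair}
\begin{algorithmic}
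\State forget the pairs recorded for $R$
\State $P\gets$ the dead vertices of level $j$ in groups earlier than $R$
\While{an admissible pair certifies some dead $v\in R\setminus P$ after $P$}
\State record the pair and add $v$ to $P$
\EndWhile
\State revive the dead vertices of $R\setminus P$, and call them \emph{stuck}
\end{algorithmic}
\end{algorithm}

A group is \emph{registered} at every vertex in the compass of one of its recorded pairs. It becomes \emph{disturbed}, and loses its registrations, when such a vertex is revived, or when an edge of $K$ at such a vertex is added, subdivided or removed. Updates are handled by Algorithm~\ref{alg:update}.

\begin{algorithm}[h]
\caption{Insertion or deletion of the edge $uv$}\label{alg:update}
\begin{algorithmic}
\State deactivate $u$ and $v$ in \textsc{dk}, and apply the update there
\State $N\gets\{u,v\}$
\For{$j=0,\dots,L-1$}
\State expose $N$ in the session of level $j$, and apply the update there
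\State revive the vertices of $\{u,v\}\cap D_j$
\If{the update removed an edge of a stored wall or leg}
\State revive all dead vertices of its region, and call the region \emph{destroyed}
\EndIf
\While{some group $R$ of level $j$ is disturbed} \textsc{Repair}$(R)$
\EndWhile
\State add the revived vertices to $N$, and add $N$ to $X_{j+1}$
\If{$|X_{j+1}|>n_{j+1}$} \textsc{Build}$(j)$ and \Return
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:inv}
Invariant \textup{(I3)} always holds between operations, and \textup{(I2)} holds with high probability.
\end{lemma}
\begin{proof}
Order $D_j$ by group, and within a group by the order of certification. Whether a pair certifies $v$ after $P$ depends only on the edges at its compass and on the intersection of $P$ with that compass. So when no group is disturbed, every dead vertex is certified after the set of its predecessors. By Lemma~\ref{lem:sound} with terminal set $Z$, the $h$-folio of $Z$ is the same in $K$ and in $K-D_j$. As $Z\cup D_j\subseteq T$, property (S1) gives (I3).

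For (I2), assume it for $j$ and consider step 3 of \textsc{Build}$(j)$. By (S1), two vertices of $X_j\setminus S$ lie in one region if and only if they lie in one component of $G_j-S$. Also by (S1), the rich sets of a trial are the same as in that component with its dead vertices removed. While the latter graph has a grid minor of side greater than $(j+1)g$, each trial yields a group with probability at least $1/(4\mu^2)$, by Lemmas~\ref{lem:sample} and~\ref{lem:sdp}. So with high probability we do not leave the region before then. Components of $G_j-S$ that avoid $X_j$ are covered by (I2) for $j$.

Thus (I2) holds for $j+1$ after the build. Later, the ends of every updated edge and all vertices entering $G_{j+1}$ are put in $X_{j+1}$. So $G_{j+1}-X_{j+1}$ only shrinks.
\end{proof}

\begin{lemma}\label{lem:time}
A repair takes time $\polylog n$, and at most $\polylog n$ groups are registered at any vertex.
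\end{lemma}
\begin{proof}
A group stores at most $m^k$ walls, each with a constant number of subwalls. We abandon a frame as soon as we see more than $M$ of its vertices. Otherwise we grow the set of inner vertices from the frame. For each new neighbor off the perimeter, we branch on whether it is inner or belongs to $A$, stopping when the bound $M$ or $a$ is exceeded. This has $\Oh(M^{a+1})$ outcomes. They include every admissible pair, up to vertices of $A$ with no inner neighbor, which affect neither flatness nor certification. Each test takes time polynomial in $M$.

Now consider the groups registered at a vertex $y$. At most one region has a stored wall through $y$. From every other region with such a group, choose one recorded pair whose compass contains $y$. Lemma~\ref{lem:cong} bounds the number of these regions by $(M+2)^{a+1}$. Each region has at most $m$ groups.
\end{proof}

The next lemma is the heart of the proof. Its bound does not depend on how many vertices enter $G_j$ from the earlier levels, as long as (I1) holds for $j$.

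\begin{lemma}\label{lem:revive}
In any initial segment of a period of level $j$ that contains $\nu$ edge deletions, at most $2\eps n_j+3m\nu$ vertices are revived at level $j$, apart from ends of updated edges.
\end{lemma}
\begin{proof}
Let $K_\tau$ be the graph of the session at time $\tau$, and let $K^*$ be its graph at the end of the segment. Let $K^+$ be the result of the same sequence of changes with the edge removals skipped. By (S3), $K^+$ contains a subdivision $\widetilde K_\tau$ of every $K_\tau$.

Let $B_0$ be the set of shared vertices of an $M$-division of $K^*$. By the choice of $M$, we have $m|B_0|\le\eps n_j/2$. Let $B$ consist of $B_0$, $Z$, and the ends of the deleted edges.

Call a region \emph{bad} if it is not destroyed and one of its groups has a rich subset all of whose vertices got stuck. In a region that is neither bad nor destroyed, the stuck vertices of a group $R$ are independent, so they number at most $\eps|R|/2$. We show that there are at most $|B|$ bad regions. At most $\nu$ regions are destroyed, so the number of revived vertices is then at most
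\[
\eps n_j/2+m\bigl(\nu+|B_0|+h+2\nu\bigr)\le2\eps n_j+3m\nu .
\]

\emph{Choosing tiles.} A bad region has a group $R$ with a stored wall all of whose feet got stuck. This wall and its legs are present in the minor-free graph $K^*$. By the choice of $r_2$, it has a subwall $\Omega$ that is flat in $K^*-A$, for some $A$ with $|A|\le a$, and contains $\lambda+3a$ tiles with disjoint compasses.

A vertex $x\in A$ may be a subdividing vertex of $\widetilde K_\tau$ for some times $\tau$. At all such times it has the same two neighbors in $\widetilde K_\tau$. Discard the tiles whose compass contains one of these at most $2a$ neighbors, and the at most $a$ tiles with a leg meeting $A$. At least $\lambda$ tiles remain.

We claim that the compass of each remaining tile meets $B$. Then Lemma~\ref{lem:flaps}, applied in $K^*$ to one wall $\Omega$ from each bad region, bounds the number of bad regions by $|B|$.

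\emph{A tile avoiding $B$ is flat at all times.} Suppose the compass of a remaining tile avoids $B$, and let $W$ be its frame. The compass is connected and avoids $B_0$, so it has at most $M$ vertices. No deleted edge has an end in it, so the tile is flat in $K^+-A$ with the same compass.

Put $A_\tau=A\cap V(K_\tau)$. No vertex of $A\setminus A_\tau$ has a neighbor in this compass in $\widetilde K_\tau$. Therefore the tile is flat in $K_\tau-A_\tau$, and its compass there is contained, up to subdivision, in the final one. So $(W,A_\tau)$ is admissible for $R$ at every time $\tau$.

\emph{The folios grow too often.} Consider the repairs of $R$ in which a marked foot of the tile gets stuck. By Lemma~\ref{lem:sparse}, at most $c_0$ marked feet get stuck in each of them. All $c_1$ marked feet get stuck eventually, so there are more than $(a+1)(q\varphi+1)$ such repairs. The set $A_\tau$ only grows, so it is the same in more than $q\varphi+1$ of them.

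Let $\sigma<\tau$ be the times of two of these repairs, and let $P_\sigma,P_\tau$ be the final values of $P$. Let $v$ be a marked foot that gets stuck at time $\tau$. No vertex dies after step 3 of the build, so $P_\tau\cup\{v\}\subseteq P_\sigma$. Write $F_i^\tau$ for the graph $F_i$ defined by $(W,A_\tau)$ in $K_\tau$. No edge at the compass is ever removed. So by (S3), $F_i^\tau(P_\tau\cup\{v\})$ contains a subdivision of $F_i^\sigma(P_\sigma)$ with the same terminals. Hence, for all $i\le q$,
\[
\mathrm{folio}\,F_i^\sigma(P_\sigma)\ \subseteq\ \mathrm{folio}\,F_i^\tau(P_\tau\cup\{v\})\ \subseteq\ \mathrm{folio}\,F_i^\tau(P_\tau).
\]
Since $v$ is not certified after $P_\tau$, the second inclusion is strict for some $i$. So the total size of these $q$ folios increases more than $q\varphi$ times. This is impossible, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:folio}]
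By Lemma~\ref{lem:revive}, right after \textsc{Build}$(j)$ we have $|X_{j+1}|\le n_j/8+2\eps n_j\le n_{j+1}/2$. Together with the test in Algorithm~\ref{alg:update}, this gives (I1).

Consider $\nu=\Oh(n)$ operations. Let $t_0=2\nu$. For $j\ge1$, let $t_j$ be the total size of the sets $N$ that Algorithm~\ref{alg:update} adds to $X_j$, and put $t=\max_jt_j$. The set $X_{i+1}$ overflows at most $4t/n_i$ times. So the number $p_j$ of periods of level $j$ satisfies
\[
n_jp_j\le n_j+\sum_{i\le j}\frac{4t\,n_j}{n_i}\le n_j+8t .
\]
Lemma~\ref{lem:revive} gives $t_{j+1}\le t_j+3m\nu+2\eps(n_j+8t)$. Summing over the levels,
\[
t\le2\nu+3mL\nu+4\eps n+16\eps Lt .
\]
As $16\eps L\le1/2$, we get $t=\Oh(n+mL\nu)$. Thus $\sum_jn_jp_j\le n\polylog n$.

Building level $j$ switches only vertices of $\bigcup_{i\ge j-1}X_i$ in \textsc{dk}, and there are $\Oh(n_j)$ of them. The active set is always contained in a set that satisfies (I2). Steps 1--4 take time $n_j\polylog n$. During a period, the session exposes $\Oh(n_j)$ vertices and receives one edge update per operation. By Lemma~\ref{lem:time}, each change of $K$ and each revival costs $\polylog n$. Hence, with high probability, the total time is $n\polylog n$. Every random step uses fresh bits and succeeds with high probability on every input, so this also holds for adaptively chosen operations.

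We restart after every $n$ operations, and whenever this time bound is exceeded, by inserting the $\Oh(n)$ current edges into a new instance. This gives the expected amortized bound. The answers rely only on (S1) and (I3), so they are always correct.

It remains to allow arbitrary roots. Replace $h$ by $2h$, and let the fixed root set consist of $2h$ new isolated vertices. For a query, join two of them to each queried vertex; the graph stays minor-free. Read off the rooted minors in which each such pair has a common image, and then delete the added edges.
\end{proof}

\section{Dynamic minor testing}

To remove the promise on $G$, we use the delayed edge insertions of Eppstein et al.~\cite{EGIS96}, which also underlie~\cite{DPRSW26}.

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
If $H$ has no edges, the answer depends only on $n$. Otherwise let $h=\max(5,|V(H)|+1)$. We keep an $H$-minor-free spanning subgraph $G'$ of $G$ in the data structure of Theorem~\ref{thm:folio}, and the other edges in a queue. An inserted edge joins the queue. A deleted edge is removed from wherever it is kept.

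To answer a query, move edges from the queue to $G'$ one at a time, calling \textsc{Folio}$(\emptyset)$ after each. An $H$-minor-free graph plus one edge has no $K_h$ minor, so the promise is respected. If $H$ appears, return the last edge to the queue and answer \textbf{Yes}. If the queue becomes empty, then $G'=G$ and we answer \textbf{No}. A query makes at most one unsuccessful move, and each successful move is charged to an insertion.
\end{proof}

Corollary~\ref{cor:closed} follows by running one copy for each minimal excluded minor.

\section{Conclusions}

We have shown that every minor-closed property can be maintained in polylogarithmic amortized time. Three limitations remain.
\begin{itemize}
\item The exponent of $\log n$ depends on $H$. This comes from listing rich sets, from the semidefinite program, and from handling the sets $A$ in Lemma~\ref{lem:time}. Is time $f(H)\log^cn$ possible with an absolute constant $c$?
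\item Our bounds are amortized and randomized. Randomness is used in the trials and for the cuts in Appendix~\ref{app:dk}. We also use well-quasi-ordering in Appendix~\ref{app:kernel}, so we give no explicit constants.
\item Theorem~\ref{thm:folio} needs a minor-free graph. Rooted queries in arbitrary graphs would require a version of Lemma~\ref{lem:revive} for large clique minors.
\end{itemize}

\appendix

\section{Kernels for folios and cuts}\label{app:kernel}

Fix $d$. A \emph{kernel} of $(F,T)$ is a graph $K\equiv^d_TF$ with $T\subseteq V(K)\subseteq V(F)$, given with a subdivision of $K$ in $F$ that fixes $V(K)$. The following lemma combines irrelevant vertices with protrusion replacement~\cite{BFLPST16}.

\begin{lemma}\label{lem:kernel}
For minor-free $F$, a kernel with $\Oh(|T|+1)$ vertices can be computed in polynomial time.
\end{lemma}
\begin{proof}
We first find an equivalent minor of this size in which the terminals stay distinct. Graphs with a bounded number of labelled terminals are well-quasi-ordered under such minors~\cite{GM23}. So for bounded $|T|$, each folio has finitely many minor-minimal graphs, and the claim follows.

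Let $|T|$ be large. Suppose $\tw(F)>C\sqrt{|T|}$ for a large constant $C$. Then $F$ has a large grid minor, and hence a large legged wall. Theorem~\ref{thm:fwt} gives a set $A$ and $|T|+a+1$ tiles, for this $d$, that are flat in $F-A$ and have disjoint compasses. For one of them, the compass avoids $T$ and the legs avoid $A$. By Lemmas~\ref{lem:sparse} and~\ref{lem:sound}, we can delete a vertex and preserve equivalence.

So assume $\tw(F)\le C\sqrt{|T|}$. Split $F$ along a separation of order $\Oh(\sqrt{|T|})$ that is balanced for $T$, add the separator to the terminals of both sides, and recurse. By Fact~\ref{fact:rec} we end with $\Oh(|T|)$ graphs with boundedly many terminals. Gluing their small minors gives the desired minor.

Take a minimal model of this minor in $F$. Keep the terminals, the ends of edges between branch sets, and one vertex of each branch set, and suppress all other vertices of degree two. The result has $\Oh(|T|+1)$ vertices. It lies between the minor and $F$ in the minor order, so it is a kernel.

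To compute a kernel, take an $r$-division for a large constant $r$. Replace each subgraph by a smallest kernel, read from a finite table, using its shared vertices and its vertices in $T$ as terminals. The result is a kernel with at most $|V(F)|/2+\Oh(|T|+1)$ vertices. Repeat.
\end{proof}

Kernels need not preserve large cuts, so we keep a second summary. The \emph{torso} of $F$ on $V'\subseteq V(F)$ joins two vertices of $V'$ when some path between them has no internal vertex in $V'$. A separation of a torso extends to a separation of $F$ with the same separator. A \emph{cut summary} of $(F,T)$ is a torso on a superset of $T$ that has the same maximum number of disjoint $A$--$B$ paths as $F$, for all $A,B\subseteq T$, possibly intersecting.

Kratsch and Wahlstr\"om~\cite{KW20} compute in polynomial time a set of $\Oh(|T|^3)$ vertices that contains a minimum $A$--$B$ vertex cut for all such $A,B$. The failure probability is exponentially small in $|V(F)|$, and padding makes it $n^{-C}$ for any constant $C$. This gives a cut summary with $\Oh(|T|^3)$ vertices.

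Cut summaries are preserved by deleting terminals, because linking $A$ to $B$ while avoiding $S\subseteq T$ is the same as linking $A\cup S$ to $B\cup S$. They are also preserved by gluing along terminals. Indeed, orient a family of disjoint paths in the glued graph. Its portion in one summary links some $A$ to some $B$, avoiding the terminals used only elsewhere. Exchanging this portion for one in the original graph leaves as many paths between the same two sets, and possibly some cycles.

\section{Dynamic kernels with vertex activation}\label{app:dk}

We prove Lemma~\ref{lem:dk}. In this appendix \emph{small} means $(w\log n)^{\Oh(1)}$, and $L=\lfloor\log_2n\rfloor+1$. We keep $n_i=n/2^i$. We use the following standard consequence of sparsity; see~\cite{Gaj17}.

\begin{fact}\label{fact:nbhd}
Let $Y$ be a vertex set in a minor-free graph. Consider disjoint connected sets outside $Y$ with pairwise distinct neighborhoods in $Y$. Then the number and the total size of these neighborhoods are $\Oh(|Y|+1)$.
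\end{fact}

\paragraph{Parts and classes.}
We maintain sets $V(G)=V_0\supseteq V_1\supseteq\dots\supseteq V_L$. The \emph{rank} of $v$ is the largest $i$ with $v\in V_i$. Let $\dot G$ be $G$ with every edge subdivided once; it is minor-free. The subdividing vertices count as active and lie in no $V_i$.

An \emph{$i$-part} is a component of the subgraph of $\dot G$ induced by the active vertices outside $V_i$. Its \emph{key} is its set of neighbors in $V_i$. An \emph{$i$-class} is the set of all $i$-parts with a given key. For $v\in V_i$, let $\deg_i(v)$ be the number of $i$-classes with $v$ in their key.

For a large constant $C$, put $p=(Cw\log n)^6$, $\Delta=CL$ and $\delta=1/(8L)$. Between operations:
\begin{enumerate}[label=(A\arabic*),nosep]
\item $|V_i|\le n_i$, and in particular $V_L=\emptyset$;
\item the closed neighborhood of every $(i+1)$-part contains at most $p$ vertices of rank $i$;
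\item every inactive vertex $v$ of rank $i$ has $\deg_i(v)\le\Delta$.
\end{enumerate}
By (A2), a key has at most $pL$ vertices outside the top set of the chain. When keys are small, an active vertex $v$ of rank $i$ below the top has small $\deg_i(v)$. This follows from Fact~\ref{fact:nbhd}, since the keys containing $v$ lie in the closed neighborhood of its $(i+1)$-part.

\paragraph{The tree.}
Each $i$-class is the root of a balanced binary tree whose leaves are the \emph{$i$-items} with its key. The $0$-items are the edges of $G$. There are two kinds of $(i+1)$-items.
\begin{itemize}[nosep]
\item An $(i+1)$-part that contains vertices of rank $i$. It \emph{owns} these vertices. Its children are the $i$-classes with an owned vertex in their key.
\item An $i$-class whose key has no active vertex of rank $i$, viewed as a set of $(i+1)$-parts. That class is its only child.
\end{itemize}
Between operations these nodes form one tree, of small depth and degree.

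Every node $x$ is a set of parts with a common key. Let $G_x$ be the graph whose vertices are the key and the vertices of $G$ in these parts. Its edges are the edges of $G$ that are subdivided in these parts and have both ends in $G_x$. Then $G_x$ is the union of the children's graphs and the owned vertices, minus the inactive vertices that leave the key.

At $x$ we store a kernel and a cut summary of $G_x$, with the key as terminals. At a $0$-item both are $G_x$ itself. Elsewhere we compute them from those of the children, in small time, by Appendix~\ref{app:kernel}. In particular, the kernel at $x$ comes with a subdivision in the union of the children's kernels and the owned vertices.

\paragraph{Promotions.}
To \emph{promote} a vertex $v$ of rank $i$ is to add it to all sets of the current chain. This preserves (A2). On each level above $i$, only the following classes change.
\begin{itemize}[nosep]
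\item If $v$ is active: the class of the part containing $v$, and the classes of its fragments. Their keys lie in the old key plus $v$, so their number is small by Fact~\ref{fact:nbhd}.
\item If $v$ is inactive: the at most $\deg_i(v)$ classes with a part adjacent to $v$, and as many new classes.
\end{itemize}
Going upwards, we recompute the items above the changed classes by a search through the active vertices of the current rank, and update the binary trees and summaries. As long as keys are small, this takes time $1+\deg_i(v)$ times a small factor.

To perform an operation, we promote the one or two vertices involved. Then switching a vertex changes no part, and an edge update changes one class per level. Next we restore (A1): while it fails, we take the least $j$ with $|V_{j+1}|>n_{j+1}$ and \emph{rebuild above $j$}. Finally, while some vertex violates (A3), we promote it and restore (A1) again.

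\paragraph{Rebuilding.}
To rebuild above $j$, forget $V_{j+1},\dots,V_L$ and construct $V_{i+1}$ for $i=j,\dots,L-1$ in turn. At the start of each step, $V_i$ is the top set, $|V_i|\le n_i$, and the keys of $i$-classes have size at most $b=pL+2$.

We cover $V_i$ by \emph{clusters}, and assign each $i$-class to a cluster containing its key. The incidence graph of $V_i$ and the $i$-classes is minor-free, and has $\Oh(n_i)$ vertices by Fact~\ref{fact:nbhd}. Take its $r$-division for $r=(Cb/\delta)^3$. The vertices of $V_i$ in each subgraph form a cluster, which receives the unshared classes of that subgraph. Each shared class gets its key as a separate cluster. The clusters have size at most $r$ and total size $\Oh(n_i)$. At most $\delta n_i/2$ vertices lie in two of them.

While a cluster $R$ has more than $p$ vertices, we split it. Let $G_R$ be the union of $R$ and the graphs of its classes. All vertices of $G_R-R$ are active, so $G_R$ has no $|R|+1$ disjoint grid models of side $w+2$. Hence $\tw(G_R)=\Oh(w\sqrt{|R|})$, and $G_R$ has a separation of this order that is $\frac23$-balanced for $R$. By Menger's theorem, so does the union of the cut summaries.

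In this union, which is small, apply the polynomial-time approximation for balanced separators~\cite{FHL08}. It loses a factor $\Oh(\log n)$ in the order and relaxes the balance to $\frac34$. By the choice of $p$, the order is at most $|R|^{2/3}$. Promote the separator to $V_i$, and replace $R$ by its two sides, each together with the separator. The separation extends to $G_R$, so each class arising from those of $R$ has its key in one new cluster, to which we assign it. Every new key contains a newly promoted vertex, so classes of other clusters are unaffected. Keys stay small throughout.

Finally, let $V_{i+1}$ be the set of vertices lying in two clusters. It includes the promoted vertices, and $|V_{i+1}|\le\delta n_i$ by Fact~\ref{fact:rec}. The vertices of $V_i$ in the closed neighborhood of an $(i+1)$-part lie in a single cluster. This gives (A2), and the bound on keys for the next step. We build the nodes of level $i+1$ from scratch. The whole rebuild takes time $n_j$ times a small factor.

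\paragraph{Amortization.}
Let $\Phi=\sum_{i\ge1}|V_i|$. A rebuild above $j$ removes more than $n_j/2$ from $\Phi$ and adds at most $2L\delta n_j$. So it lowers $\Phi$ by at least $n_j/4$. It also leaves (A1) true above $j$. Hence the successive rebuilds that restore (A1) have decreasing $j$, and $|V_i|=\Oh(n_i)$ at all times for $i<L$. A promotion outside a rebuild raises $\Phi$ by at most $L$.

It remains to bound the promotions caused by (A3). Consider the interval from a construction of $V_{i+1}$ until it is forgotten. In this interval $V_i$ only grows, and each vertex is promoted from rank $i$ at most once. Promotions never lower $\deg_i(v)$. Indeed, promoting an inactive vertex only refines the classes. Promoting an active vertex may split a part adjacent to $v$, but then some fragment is adjacent to $v$ and has a new key. An edge deletion lowers two degrees by at most one each.

Apply Fact~\ref{fact:nbhd} at the end of the interval. It shows that the degrees of the vertices promoted from rank $i$, taken at their promotion, sum to $\Oh(n_i)$ plus twice the number of deletions in the interval. This sum bounds the cost of these promotions up to a small factor. Divided by $\Delta$, it bounds the number of those caused by (A3).

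A rebuild above $j$ starts one interval for each $i\ge j$. For large $C$, the terms $\Oh(n_i)$ of these intervals contribute at most $n_j/8$ to $\Phi$. So over $\nu$ operations, the sum of $n_j$ over all rebuilds is $\Oh(n+L\nu)$. This proves the time bound.

\paragraph{Sessions.}
We keep time-stamped versions of all memory cells, so a session can read the tree as it was when the session began, with logarithmic overhead. The session maintains a set of \emph{open} nodes, closed under taking ancestors and initially empty. Its \emph{frontier} consists of the topmost nodes that are not open. Let $T$ consist of the exposed vertices and the vertices owned by open nodes. Let $K$ be the union of $T$ and the kernels at the frontier, minus the vertices that are neither active nor exposed.

To expose a vertex $v$ of rank $i$, open all proper ancestors of the $i$-classes with $v$ in their key. If $v$ is active, also open its owner and the owner's ancestors. The number of these nodes is small, because $\deg_i(v)$ is small. Edges inserted in the session are added to and removed from $K$ directly. To delete an older edge, open all proper ancestors of its $0$-item and discard that item. There are only $\Oh(|X|)$ older edges between exposed vertices.

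Every edge of $G[U\cup X]$ not inserted in the session lies in the graph of exactly one frontier node. These graphs meet only in their keys, and every key vertex present in $K$ lies in $T$. So (S1) follows by gluing, $K$ is a minor of $G$, and each component of $K-T$ lies in one kernel. With the bound on the number of open nodes, this gives (S2) and the amortized time.

Opening a node replaces its kernel by a graph that contains a subdivision of it. Exposing an inactive vertex adds that vertex and its edges. This gives (S3). Finally, the kernels are computed deterministically, while the cut summaries and the promise on treewidth serve only to find separators. So (S1) holds unconditionally. \qed

\end{document}
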